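\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}

\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\newcommand{\DKL}{D_{\mathrm{KL}}}
\newcommand{\URsub}{\mathbf{UR}^{\subset}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\miss}{\mathsf{miss}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Optimal Lower Bounds for Streaming Connectivity\\ and for Low-Error Distributed Spanning Forest Computation}
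\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We strengthen the spanning forest lower bounds of Nelson and Yu in both of their models:
\begin{itemize}
\item A data structure that processes edge insertions and deletions on $n$ vertices needs $\Omega(n\log^3 n)$ bits of memory merely to decide, with probability $2/3$, whether the final graph is connected. This matches the AGM sketch. The best previous lower bound was $\Omega(n\log n)$. The same bound holds for $s$--$t$ connectivity and for bipartiteness.
\item In the distributed sketching model, computing a spanning forest with failure probability $\delta$ takes $\Omega(\log(n/\delta)\log^2 n)$ bits per vertex on average whenever $\delta\ge 2^{-n^{c}}$, for an absolute constant $c>0$. This is optimal, and proves a conjecture of Nelson and Yu in this range.
\end{itemize}
We also show that connectivity can be decided with $O(\log^3 n+\sqrt{\log(1/\delta)}\log n)$ bits per vertex. So in both models decision is as hard as search at constant error, and polynomially easier at very small error.
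\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that edges are added one at a time to a graph on $n$ vertices, and that at the end we must say whether the graph is connected. Keeping the current partition into components takes $O(n\log n)$ bits, and Sun and Woodruff \cite{SW15} showed that randomized algorithms can do no better. An entire spanning forest fits in the same space, so here nothing is saved by asking for only one bit of output.

Is anything saved when edges can also be deleted? The sketch of Ahn, Guha and McGregor \cite{AGM12} (the AGM sketch) finds a spanning forest in this setting with $O(n\log^3 n)$ bits. Nelson and Yu \cite{NY19} proved this optimal. They also showed that the space needed for failure probability $\delta>2^{-n^{1-\epsilon}}$ is $\Theta(n\log(n/\delta)\log^2 n)$, and Chao, Cen, Ma and Wang \cite{CCMW26} recently settled the remaining values of $\delta$. These lower bounds work by extracting edges from the output, and say nothing about the decision problem. Yu \cite{Yu21} extended the $\Omega(\log^3 n)$ bound per vertex to the decision problem in the distributed model described below, and left streaming open. For streaming connectivity the best lower bound has remained the insertion-only bound $\Omega(n\log n)$; see the open problems in \cite{SY25}. Our main result closes this gap.

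\paragraph{Our Contribution I.} For every constant $\epsilon>0$, a fully dynamic data structure that decides connectivity with probability $1/2+\epsilon$ must use $\Omega(n\log^3 n)$ bits (Theorem~\ref{thm:stream}). The data structure need not be a linear sketch. The graph is simple at all times, and there is a single query.

\bigskip

In the distributed sketching model, each vertex sees its own neighborhood and a public random string, and sends one message to a referee who must produce the answer. Nelson and Yu showed that $O(\log(n/\delta)\log^2 n)$ bits per vertex suffice for a spanning forest and that $\Omega(\log^3 n)$ are necessary. They conjectured that the upper bound is tight for all $\delta>2^{-n^{1-\epsilon}}$. Their reduction loses an additive $1/\mathrm{poly}(n)$ in the error, so it cannot see smaller $\delta$. Robinson and Tan \cite{RT26} recently gave the first bound that grows beyond $\log^3 n$, namely $\Omega(\min\{n,\log(1/\delta)\}^{1/3})$ for the longest message. It holds for connectivity as well.

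\paragraph{Our Contribution II.} For $2^{-n^{1/300}}\le\delta\le1/2$, computing a spanning forest in the distributed sketching model requires expected average message length $\Omega(\log(n/\delta)\log^2 n)$ (Theorem~\ref{thm:dist}).

\bigskip

One might expect a common strengthening of the two results, with $\log(n/\delta)\log^2 n$ bits per vertex needed for connectivity too. This is false.

\paragraph{Our Contribution III.} Connectivity can be decided with failure probability $\delta$ by a linear sketch with $O(\log^3 n+\sqrt{\log(1/\delta)}\log n)$ bits per vertex (Theorem~\ref{thm:upper}). In particular, the space complexity of fully dynamic connectivity is $\Theta(n\log^3 n)$ throughout the range $2^{-\log^4 n}\le\delta\le 1/2-\epsilon$. For comparison, the best known deterministic protocol for connectivity uses about $n/3$ bits per vertex \cite{HL26}.

\bigskip

Contribution II does not cover the whole conjectured range. We have not optimized the exponent $1/300$, but the method hides one bit per vertex and so cannot pass $\log(1/\delta)\approx\sqrt n$. The conjecture remains open for smaller $\delta$, and so does the exact dependence on $\delta$ for connectivity.

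Section~\ref{sec:overview} outlines the proofs. Contribution I is proved in Section~\ref{sec:stream}, Contribution II in Section~\ref{sec:dist}, and Contribution III in Appendix~\ref{app:upper}.

\section{Proof Overview}\label{sec:overview}

As in \cite{NY19}, the source of hardness is the universal relation problem $\URsub$. Alice has a set $S$, Bob has a subset $T$, and after one message Bob must name an element of $D=S\setminus T$. Kapralov et al.\ \cite{KNPWWY17} determined its complexity. We need a version in which Bob may output a list of sets, and succeeds if one of them lies inside $D$.

The following notation is used in both lower bounds. Logarithms are to base $2$. A \emph{$\theta$-sample} of a set keeps each element independently with probability $\theta$. Let $\lambda$ be a large integer, let $h$ be an integer in $[1,\sqrt\lambda]$, and put
\[
U=\lambda^{13},\qquad p=\lambda^{-8},\qquad r=\lfloor h\ln\lambda\rfloor,\qquad \theta_j=\lambda^{-3}e^{-j/h}.
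\]
Thus $\lambda^{-4}\le\theta_j\le\lambda^{-3}$ for $0\le j<r$. Let $\mu$ be the law of a $p$-sample of $[U]$. Call $S\subseteq[U]$ \emph{regular} if $\lambda^5/2\le|S|\le2\lambda^5$. By the Chernoff bound, the irregular sets have $\mu$-measure at most $\lambda^{-r}$.

\begin{definition}
A \emph{list decoder} assigns to each $0\le j<r$ and $T\subseteq[U]$ a family $\cA_j(T)$ of nonempty subsets of $[U]$ with $\sum_{A\in\cA_j(T)}(\lambda p)^{|A|}\le1$. For $S\subseteq[U]$, with $D_j$ a $\theta_j$-sample of $S$, let
\[
\miss(S)=\sum_{j<r}\Pr\big(D_j\text{ contains no member of }\cA_j(S\setminus D_j)\big).
\]
\end{definition}

\begin{lemma}\label{lem:ur}
For every list decoder, $\mu\{S:\miss(S)\le e^{-2h}/2\}\le2\lambda^{-r}$.
\end{lemma}

A list decoder describes Bob's behavior on one message, so the lemma says that Alice needs about $r\log\lambda=\Theta(h\log^2\lambda)$ bits. The proof, in Appendix~\ref{app:ur}, adapts the subsampling arguments of \cite{KNPWWY17,Yu21}. We will also use the standard fact that for every event $\cE$,
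\begin{equation}\label{eq:kl}
\DKL(\cP\|\cQ)\ge\cP(\cE)\log(1/\cQ(\cE))-1.
\end{equation}

\subsection{Data structure space lower bound}

Yu \cite{Yu21} introduced a decision version of $\URsub$. Bob also holds a two-coloring of the universe under which $D$ is monochromatic, and he must find its color. Yu gave a gadget that is connected exactly when the XOR of many such colors is $1$.

To get a bound of $n\log^3 n$ from this, $\Omega(n)$ instances must be placed on $n$ vertices, so many instances must share a universe and a coloring. This rules out the usual direct sum embedding. Bob's inputs in the other instances depend on the coloring, so making them public would reveal the coloring to Alice. Handing the other instances to Bob entirely does not help, since Alice could then send the sum of their sketches. The difficulty is real: Contribution III works by using the other instances to correct errors in one of them.

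We replace the embedding by a decoupling lemma. Alice inserts a random bipartite graph, viewed as a matrix, and sends $L$ bits per row. Bob picks a few small blocks, each with $k$ rows and $U\ll k$ columns, and is told all entries that share a row or column with a block but lie outside the blocks. He can therefore cut the blocks out of the graph. We show that the rows of the blocks are still nearly independent from his point of view, for two reasons.
\begin{itemize}
\item After a random number of other rows is revealed, a few random rows are nearly independent given the message.
\item Revealing the rest of a random column uncovers only $O(L)$ further bits of the message, and there are far fewer columns than rows.
\end{itemize}
Each row then behaves like a separate instance with an $O(L)$-bit message that was chosen without knowledge of the coloring. If $L\ll\log^3 n$, an $n^{-c}$ fraction of the colors remains uncertain, and this makes the XOR unpredictable.

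\subsection{Distributed sketching lower bound}

We use graphs of the same shape as \cite{NY19}. There are many \emph{hubs}, each adjacent to private leaves and to some of a few shared \emph{columns}. The referee must find a column adjacent to each hub. Robinson and Tan \cite{RT26} put every hub into a rare state, in which its message is consistent with two disjoint sets of columns. The columns cannot resolve all of these binary choices. But the probability of the rare state is paid once per hub, which leads to their cube root.

We pay it only once. One hub is in the rare state. Every other hub has a typical neighborhood, in which we hide a binary choice between two disjoint sets of columns, on top of further column edges that are known to the referee. The columns might now behave differently because one hub lacks these further edges. To handle this, we let each column send its message for two disjoint choices of the known edges. For \emph{any} hub $i$, each column has a version without a known edge to $i$, and choosing these versions leaves the other hubs typical. So twice the columns' messages would reveal the hidden bits of almost all hubs, which is impossible.

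\section{Fully Dynamic Connectivity Data Structure}\label{sec:stream}

We allow the data structure free access to a read-only random string.

\begin{theorem}\label{thm:stream}
Fix $\epsilon>0$. Any data structure that processes insertions and deletions of edges in a simple $n$-vertex graph, and then decides with probability at least $1/2+\epsilon$ whether the graph is connected, uses $\Omega(n\log^3 n)$ bits of memory.
\end{theorem}

Throughout this section $n$ is large, and
\[
N=\lfloor n/5\rfloor,\quad \lambda=\lfloor N^{1/20}\rfloor,\quad h=\lfloor\tfrac14\ln\lambda\rfloor,\quad q=\lambda^2,\quad k=\lambda^{15},\quad K=qk,\quad \Lambda=\tfrac14r\log\lambda.
\]
Note that $\Lambda=\Theta(\log^3 n)$. Section~\ref{sec:red} reduces the theorem to a communication problem. Sections~\ref{sec:dec} and~\ref{sec:row} prove the two lemmas that we need, and Section~\ref{sec:xor} combines them.

\subsection{Reduction from an XOR problem}\label{sec:red}

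\paragraph{Alice's input.} Alice has an $N\times N$ matrix $X$ of independent Bernoulli$(p)$ entries, with rows $X_1,\dots,X_N$. She sends an $s$-bit message $M=M(X)$. We fix $B=\lfloor N/(qU)\rfloor$ disjoint \emph{batches} of columns. Each batch consists of $q$ \emph{groups} of $U$ columns, and each group is identified with $[U]$.

\paragraph{The blocks.} Draw a permutation $\sigma$ of $[N]$, an offset $a\in\{0,\dots,\lfloor N/2\rfloor-1\}$ and a batch $b\in[B]$, uniformly and independently. Let $J=\{\sigma(a+1),\dots,\sigma(a+K)\}$, split in this order into sets $J_1,\dots,J_q$ of size $k$. Let $F_1,\dots,F_q$ be the groups of batch $b$. For $i\in J_g$, let $S_i\subseteq F_g$ be the set of ones of row $i$ in $F_g$, and let $X_i^-$ be the part of row $i$ outside $F_g$. Define $V=(M,Z_0,Z_1,Z_2)$, where
\begin{itemize}
\item $Z_0$ consists of $\sigma,a,b$, the rows $\sigma(1),\dots,\sigma(a)$, and the batches $1,\dots,b-1$ of $X$;
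\item $Z_1=(X_i^-)_{i\in J}$;
\item $Z_2$ consists of the entries of batch $b$ in the rows outside $J$.
\end{itemize}

\paragraph{Bob's input.} For each $g$, draw a uniform coloring $P_g:F_g\to\{0,1\}$. For each $i\in J_g$, independently draw a uniform \emph{label} $\ell_i\in\{0,1\}$ and a uniform $j_i\in\{0,\dots,r-1\}$. Let $D_i$ be a $2\theta_{j_i}$-sample of $S_i\cap P_g^{-1}(\ell_i)$, and let $T_i=S_i\setminus D_i$. Bob's \emph{view} is
\[
\cV=\big(V,\ P=(P_g)_g,\ (j_i,T_i)_{i\in J}\big).
\]
He also gets independent uniform rows $i_g\in J_g$ for $g\in[q]$, and must output $\ell_{i_1}\oplus\dots\oplus\ell_{i_q}$.

\begin{lemma}\label{lem:xor}
If $s\le N\Lambda/80$, then every function of $(\cV,i_1,\dots,i_q)$ differs from $\bigoplus_g\ell_{i_g}$ with probability more than $1/80$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
By taking the majority of $O_\epsilon(1)$ copies, we may assume that the error probability is at most $1/100$. We use the two-copy gadget of \cite{Yu21}. There are two vertices $(v,0),(v,1)$ for each row or column $v$ of $X$, and terminals $t_{g,0},t_{g,1}$ for $g\in\mathbb Z_q$. Extra vertices bring the total to $n$.

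For each $c\in\{0,1\}$ and each entry $X_{ix}=1$, Alice inserts the edge between $(i,c)$ and $(x,c)$. She sends the memory to Bob, who does the following for both values of $c$.
\begin{enumerate}
\item Delete every edge that meets a row of $J$ or a column of batch $b$, except the edges from $i\in J$ to $D_i$. The edges to be deleted are listed in $Z_1$, $Z_2$ and the sets $T_i$.
\item For each $g$ and $x\in F_g$, join $(x,c)$ to $t_{g,P_g(x)\oplus c}$.
\item For each $g$, join $(i_g,c)$ to $t_{g-1,c}$.
\end{enumerate}
Finally he joins $t_{0,0}$ to every vertex that is neither a terminal nor a copy of a row of $J$ or of a column of batch $b$, and makes the query.

Each $D_i$ is empty with probability at most $(1-p\lambda^{-4})^U\le e^{-\lambda}$, so with probability $1-o(1)$ none is empty. In that case, let $C_{g,y}$ consist of $t_{g,y}$, the columns joined to it in step 2, and the vertices $(i,c)$ with $i\in J_g$ and $\ell_i\oplus c=y$. Each $C_{g,y}$ is connected. The only edges between these sets are those of step 3, which join $C_{g-1,c}$ to $C_{g,c\oplus\ell_{i_g}}$. All other vertices are attached to these sets at $t_{0,0}$ and nowhere else. Hence the graph is connected if and only if $\bigoplus_g\ell_{i_g}=1$.

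Fix the random string so that the error over this input distribution is at most $1/100$. Then $M$ is a function of $X$, and Bob computes the XOR with error $1/100+o(1)$. By Lemma~\ref{lem:xor}, the memory has more than $N\Lambda/80=\Omega(n\log^3 n)$ bits.
\end{proof}

\begin{corollary}
Theorem~\ref{thm:stream} also holds for deciding whether two fixed vertices are connected, and for deciding whether the graph is bipartite.
\end{corollary}
\begin{proof}
For the first problem, use $t_{0,0}$ and $t_{0,1}$. For the second, use only the copy $c=0$, and replace Bob's final insertions by the edges $t_{g,0}t_{g,1}$ for all $g$. Each block with its two terminals is then connected and bipartite, with row $i$ on the side of $t_{g,\ell_i}$. The edges of step 3 link the blocks in a cycle, and the rest of the graph is bipartite and separate from them. So the graph is bipartite if and only if $\sum_g(\ell_{i_g}+1)$ is even.
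\end{proof}

\subsection{Decoupling lemma}\label{sec:dec}

Write $S=(S_i)_{i\in J}$. Let $\nu$ be the conditional law of $S$ given $V$, and let $\nu_i$ be the conditional law of $S_i$ given $(M,Z_0,X_i^-)$. These laws are functions of $V$. In sums over $i\in J$, rows are identified by their position in $J$.

\begin{lemma}\label{lem:dec}
We have $\E\DKL(\nu_i\|\mu)\le4s/N$ for each $i\in J$, and
\[
\E\DKL\Big(\nu\,\Big\|\,\bigotimes_{i\in J}\nu_i\Big)=O(\lambda^{15}s/N).
\]
\end{lemma}

\begin{proof}
For $0\le t<N$, let
\[
\iota(t)=I\big(X_{\sigma(t+1)};M\ \big|\ \sigma,\ b,\ \text{batches }1,\dots,b-1,\ X_{\sigma(1)},\dots,X_{\sigma(t)}\big).
\]
By the chain rule, $\sum_t\iota(t)\le s$. Since $\sigma$ is uniform, $\iota(t)$ is unchanged if $X_{\sigma(t+1)}$ is replaced by any later row. The rows are independent under the conditioning, and conditioning on one more independent row cannot decrease the mutual information. Hence $\iota$ is nondecreasing, and
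\[
\iota(t)\le s/(N-t)\le4s/N\qquad\text{for }t\le N/2+K.
\]
This gives the first statement, because
\[
\E\DKL(\nu_i\|\mu)=I(S_i;M\mid Z_0,X_i^-)\le I(X_i;M\mid Z_0)=\E_a\iota(a).
\]

The left side of the second statement is $\sum_iH(S_i\mid M,Z_0,X_i^-)-H(S\mid V)=\Delta_1+\Delta_2$, where
\[
\Delta_1=\sum_{i\in J}H(S_i\mid M,Z_0,X_i^-)-H(S\mid M,Z_0,Z_1),\qquad \Delta_2=I(S;Z_2\mid M,Z_0,Z_1).
\]

\paragraph{The rows are nearly independent.} This step is the pinning argument of \cite{Mon08,RaT12}. Adding the nonnegative quantity $\sum_iH(X_i^-\mid M,Z_0)-H(Z_1\mid M,Z_0)$ to $\Delta_1$ gives
\begin{align*}
\Delta_1&\le\sum_{i\in J}H(X_i\mid M,Z_0)-H(X_J\mid M,Z_0)\\
&=I(X_J;M\mid Z_0)-\sum_{i\in J}I(X_i;M\mid Z_0)=\sum_{t<K}\E_a\big(\iota(a+t)-\iota(a)\big).
\end{align*}
The first equality holds because the rows are independent given $Z_0$. For each $t$ the sum over $a$ telescopes, leaving at most $K$ positive terms, each at most $4s/N$. Thus $\Delta_1=O(K^2s/N^2)=O(\lambda^{14}s/N)$.

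\paragraph{The columns reveal little.} Since $S$ and $Z_2$ are independent given $(Z_0,Z_1)$,
\[
\Delta_2\le I(Z_2;S,M\mid Z_0,Z_1)=I(Z_2;M\mid S,Z_0,Z_1).
\]
Fix $\sigma$, $a$ and $b$. The last expression is then the information that $M$ carries about batch $b$, given the rows $\sigma(1),\dots,\sigma(a+K)$ and the batches before $b$. By the chain rule, its sum over $b$ is at most $s$. Therefore $\Delta_2\le s/B=O(qUs/N)=O(\lambda^{15}s/N)$.
\end{proof}

\subsection{Lower bound for one row}\label{sec:row}

The next lemma is a form of Yu's lower bound for the decision version of $\URsub$ \cite{Yu21}. We need it for information cost and with a coloring independent of $S$, so we give a direct proof. As in \cite{Yu21}, the point is that Bob can find the color only if the plausible sets $D$ tend to intersect. The greedy step below is the usual one for spread families \cite{ALWZ21}.

\begin{lemma}\label{lem:row}
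Let $\nu'$ be a distribution on subsets of $[U]$ with $\DKL(\nu'\|\mu)\le\Lambda$. Draw $S\sim\nu'$, and independently draw uniform $P:[U]\to\{0,1\}$, $\ell\in\{0,1\}$ and $j\in\{0,\dots,r-1\}$. Let $D$ be a $2\theta_j$-sample of $S\cap P^{-1}(\ell)$, and let $T=S\setminus D$. Then every function of $(P,j,T)$ differs from $\ell$ with probability at least $1/\lambda$.
\end{lemma}

\begin{proof}
Let $\kappa=\lambda^{-6}$ and $\eta=e^{-2h}/(8r)$. For large $\lambda$ we have $\eta\ge4/\lambda$. For each $(j,T)$, give each set $D$ disjoint from $T$ the weight
\[
w_{j,T}(D)=\nu'(T\cup D)\,\theta_j^{|D|}(1-\theta_j)^{|T|}\,\one[T\cup D\text{ is regular}].
\]
The sum of all weights, over all $j$, $T$ and $D$, is at most $r$.

\paragraph{Finding spread families.} For each $(j,T)$, start with $\cA_j(T)=\emptyset$ and repeat the following step while more than an $\eta$ fraction of the weight of $w_{j,T}$ survives. Look for a nonempty $A$ whose supersets carry more than a $\kappa^{|A|}$ fraction of the surviving weight. If there is one, add it to $\cA_j(T)$ and discard its supersets. If there is none, stop and call $(j,T)$ \emph{spread}.

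Adding $A$ multiplies the surviving weight by at most $\exp(-\kappa^{|A|})$. Hence $\sum_{A\in\cA_j(T)}\kappa^{|A|}\le1+\ln(1/\eta)\le\lambda$. As $\lambda p=\kappa/\lambda$, these families form a list decoder.

By Lemma~\ref{lem:ur}, the sets $S$ that are irregular or have $\miss(S)\le e^{-2h}/2$ have $\mu$-measure at most $3\lambda^{-r}$. By \eqref{eq:kl}, they have $\nu'$-measure at most $1/2$. So the total surviving weight is
\[
\sum_{S\text{ regular}}\nu'(S)\,\miss(S)\ge e^{-2h}/4=2\eta r.
\]
The pairs $(j,T)$ that are not spread account for at most $\eta r$ of it. The spread pairs therefore account for at least $\eta r$.

\paragraph{A spread family hides the label.} If $T\cup D$ is regular, the outcome $(P,j,T,D,\ell)$ has probability $w_{j,T}(D)\,Y_{\ell,D}(P)/(2r2^U)$, where
\[
Y_{\ell,D}(P)=\prod_{x\in D}2\cdot\one[P(x)=\ell]\ \prod_{x\in T}\frac{1-2\theta_j\one[P(x)=\ell]}{1-\theta_j}.
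\]
Fix a spread pair $(j,T)$. Let $D,D'$ be independent surviving sets, drawn in proportion to their weights, and put $Y_\ell=\E_DY_{\ell,D}$. Then $\E_PY_\ell=1$, and
\[
\E_PY_\ell^2=\Big(1+\frac{\theta_j^2}{(1-\theta_j)^2}\Big)^{|T|}\E_{D,D'}2^{|D\cap D'|},\qquad
\E_{D,D'}2^{|D\cap D'|}=\E_D\sum_{A\subseteq D}\Pr_{D'}(A\subseteq D')\le\E_D(1+\kappa)^{|D|}.
\]
Since $|T|,|D|\le2\lambda^5$ and $\theta_j^2,\kappa\le\lambda^{-6}$, the variance of $Y_\ell$ is $O(1/\lambda)$. Hence $\E_P\min\{Y_0,Y_1\}\ge1/2$. Summing over the spread pairs, any guess of $\ell$ is wrong with probability at least $\eta r\cdot\frac1{2r}\cdot\frac12=\eta/4\ge1/\lambda$.
\end{proof}

\subsection{Lower bound for the XOR problem}\label{sec:xor}

\begin{proof}[Proof of Lemma~\ref{lem:xor}]
Suppose that $s\le N\Lambda/80$ and that some function $\phi$ errs with probability at most $1/80$. Let $\cP$ be the joint law of $\cV$ and the labels. Let $\cQ$ be their joint law when, given $V$, we draw $S$ from $\bigotimes_i\nu_i$ instead of $\nu$ and then generate the colorings, the labels and the pairs $(j_i,T_i)$ as before. By Lemma~\ref{lem:dec} and data processing,
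\begin{equation}\label{eq:close}
\DKL(\cP\|\cQ)=O(\lambda^{15}\Lambda)=o(\lambda^{16}).
\end{equation}
We exhibit an event that is likely under $\cP$ and has probability $2^{-\Omega(\lambda^{16})}$ under $\cQ$.

\paragraph{Many labels are uncertain under $\cQ$.} Under $\cQ$, the triples $(\ell_i,j_i,T_i)$ are independent given $(V,P)$. Let
\[
\varepsilon_i=\min_{y\in\{0,1\}}\cQ(\ell_i=y\mid V,P,j_i,T_i),\qquad e_i=\E_{\cQ}(\varepsilon_i\mid V,P).
\]
Let $\cE_1$ be the event that $\sum_{i\in J}e_i\ge K/(4\lambda)$. It depends only on $(V,P)$, which has the same law under $\cP$ and $\cQ$.

By Lemma~\ref{lem:dec}, the average of $\DKL(\nu_i\|\mu)$ over $i\in J$ has expectation at most $\Lambda/20$. So with probability at least $9/10$ over $V$, at least half of the rows have $\DKL(\nu_i\|\mu)\le\Lambda$. Fix such a $V$. By Lemma~\ref{lem:row}, $\bar e:=\E_P\sum_ie_i\ge K/(2\lambda)$. The sum $\sum_{i\in J_g}e_i$ depends only on $P_g$ and lies in $[0,k]$, so $\sum_ie_i$ has variance at most $k\bar e$. By Chebyshev's inequality, it is below $\bar e/2$ with probability at most $4k/\bar e\le8/\lambda$. Thus $\cP(\cE_1)\ge9/10-o(1)$.

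\paragraph{Predicting the XOR nearly determines the labels.} Say that $y\in\{0,1\}^J$ \emph{fits} $\cV$ if $\phi(\cV,i_1,\dots,i_q)=\bigoplus_gy_{i_g}$ for at least $7/8$ of the tuples $(i_1,\dots,i_q)$. Let $\cE_2$ be the event that the true label vector $\ell$ fits $\cV$. By Markov's inequality, $\cP(\cE_2)\ge9/10$.

Suppose that $y$ and $y'$ both fit $\cV$, and let $d_g$ be their Hamming distance on $J_g$. Their XORs agree on at least $3/4$ of the tuples, so $\prod_g(1-2d_g/k)\ge1/2$. Taking absolute values gives $\sum_g\min\{d_g,k-d_g\}\le k$. Now choose one fitting vector, if there is one, and complement it on each subset of the blocks. This gives $2^q$ vectors, determined by $\cV$, such that on $\cE_2$ one of them is within Hamming distance $k$ of $\ell$.

\paragraph{The contradiction.} Let $y=y(\cV)$ be any one of these vectors. Under $\cQ$ the labels are independent given $\cV$, and $\ell_i\ne y_i$ with conditional probability at least $\varepsilon_i$. Therefore, on $\cE_1$,
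\[
\E_{\cQ}\big(2^{-\mathrm{dist}(\ell,y)}\mid V,P\big)\le\E_{\cQ}\Big(\prod_i(1-\varepsilon_i/2)\ \Big|\ V,P\Big)=\prod_i(1-e_i/2)\le e^{-K/(8\lambda)}.
\]
By Markov's inequality and a union bound, $\cQ(\cE_1\cap\cE_2)\le2^{q+k}e^{-K/(8\lambda)}=2^{-\Omega(\lambda^{16})}$. But $\cP(\cE_1\cap\cE_2)\ge3/4$. By \eqref{eq:kl}, this contradicts \eqref{eq:close}.
\end{proof}

\section{Distributed Sketching Lower Bound}\label{sec:dist}

\begin{theorem}\label{thm:dist}
Let $2^{-n^{1/300}}\le\delta\le1/2$. Suppose that a public-coin sketching protocol, on every $n$-vertex graph, outputs a spanning forest with probability at least $1-\delta$ and has expected average message length at most $L$. Then $L=\Omega(\log(n/\delta)\log^2 n)$.
\end{theorem}

For $\delta\ge1/n$ this is the $\Omega(\log^3 n)$ bound of \cite[Theorem 1]{NY19}, so we assume $\delta<1/n$. In this section $n$ is large, and
\[
\lambda=\lfloor n^{1/130}\rfloor,\quad h=\lfloor\tfrac18\ln(1/\delta)\rfloor,\quad N=\lambda^{100},\quad m=\lambda^{29},\quad\rho=\lambda^{-73},\quad\Gamma=4re^{2h}.
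\]
Then $1\le h\le\sqrt\lambda$ and $r\log\lambda=\Theta(\log(1/\delta)\log^2 n)$. We suppose that $L\le(r\log\lambda)/200$, so that in particular $L=o(\lambda)$, and derive a contradiction.

We may assume that the protocol begins by renaming the vertices with a public random permutation. The expected message length of a vertex then depends only on its degree $d$. For $d\le n/2$ it is at most $2L$, because at least half of the vertices of $K_{d,n-d}$ have degree $d$. All degrees below are at most $n/2$.

\subsection{Pairing lemma}

We first restate the hardness of $\URsub$ as a coupling. Let $\hat\mu$ be the law of $(S\setminus D,D)$, where $S\sim\mu$, $j<r$ is uniform, and $D$ is a $\theta_j$-sample of $S$. Inequalities between measures are pointwise.

\begin{lemma}\label{lem:pair}
Let $\cY$ be a family of subsets of $[U]$, colored with at most $\lambda^{r/2}$ colors. Consider triples $(T,D,D')$ of pairwise disjoint sets such that $D,D'\ne\emptyset$ and such that $T\cup D$ and $T\cup D'$ are members of $\cY$ of the same color. There is a measure $\pi$ on these triples, symmetric in $D$ and $D'$, such that
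\begin{enumerate}[(i)]
\item the marginal of $T\cup D$ is at most $\mu$;
\item the marginal of $(T,D)$ is at most $\Gamma\hat\mu$;
\item the total mass is at least $\mu(\cY)-3\lambda^{-r/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a symmetric $\pi$ of maximum mass subject to (i) and (ii). Call a set $Y$, or a pair $(T,D)$, \emph{full} if the corresponding inequality is tight. The mass of $\pi$ is at least the $\mu$-measure of the full sets.

Fix a color. For each $T$, consider the nonempty $D$ disjoint from $T$ such that $T\cup D$ is regular and has this color, and neither $T\cup D$ nor $(T,D)$ is full. Any two such sets $D,D'$ intersect, since otherwise we could add weight to $(T,D,D')$ and $(T,D',D)$. If there is such a set, choose one and let $\cA_j(T)$ consist of its singletons, for all $j$. Otherwise let $\cA_j(T)=\emptyset$. This is a list decoder, since $2\lambda^5\cdot\lambda p\le1$.

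Let $Y$ be regular, of this color, and not full. A sample $D$ of $Y$ is missed only if it is empty or $(Y\setminus D,D)$ is full. By (i), the full pairs with union $Y$ have $\hat\mu$-measure at most $\mu(Y)/\Gamma$. Hence
\[
\miss(Y)\le re^{-\lambda/2}+r/\Gamma\le e^{-2h}/2.
\]
By Lemma~\ref{lem:ur}, such sets $Y$ have measure at most $2\lambda^{-r}$. Summing over the colors and adding the irregular sets gives (iii).
\end{proof}

\subsection{Hard instance}

The graph has \emph{hubs} $w\in\mathbb Z_m$, further vertices $[N]\times\mathbb Z_m$, and isolated vertices that bring the total to $n$. Let $R$ be a $\rho$-sample of $[N]$, and let $\gamma:[N]\to\mathbb Z_m$ be uniform. Define
\[
\beta_w(x)=\begin{cases}(x,\gamma(x))&x\in R,\\(x,\gamma(x)+w)&x\notin R.\end{cases}
\]
A choice of sets $S_w\subseteq[N]$ defines the graph in which each hub $w$ is joined to $\beta_w(S_w)$. For $x\in R$ we call the vertex $(x,\gamma(x))$ \emph{column} $x$. Every vertex other than the hubs and the columns has degree at most one.

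Let $\omega$ consist of the public coins, $R$ and $\gamma$. Let $\sk_w(S)$ be the message of hub $w$ when its neighborhood is $\beta_w(S)$. For each fixed $w$, the set $R$ is independent of the pair (public coins, $\beta_w$), and hence of the function $\sk_w$.

For a hub $w$, a \emph{window} $W\subseteq[N]$ of size $U$, and a set $E\subseteq[N]\setminus W$, color each $Y\subseteq W$ by the pair
\[
\big(\sk_w(Y\cup E),\ \sk_w(Y)\big).
\]
Let $\cY$ consist of the sets $Y$ for which the two messages have total length at most $40L$. These use at most $2^{80L+2}\le\lambda^{r/2}$ colors. Apply Lemma~\ref{lem:pair}, identifying $W$ with $[U]$, and average over a uniform window $W$ and a $p$-sample $E$ of $[N]\setminus W$. The result is a measure $\pi_w$ on tuples $(W,E,T,D,D')$, determined by $\sk_w$. By Markov's inequality and (iii), its expected mass is at least $9/10-o(1)$.

For such a tuple, write $S=E\cup T\cup D$ and $\Delta=D\cup D'$. We want $\Delta$ to consist of columns, so we define
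\[
\pi_w^R=\tfrac14\,\rho^{-|\Delta|}\,\one[\Delta\subseteq R]\cdot\pi_w.
\]
If this measure has mass more than $1$, we replace it by zero. The next claim controls the reweighting.

\begin{claim}\label{cl:moment}
Let $Y\subseteq[N]$. Let $\xi$ be a measure on pairs $(W,A)$ with $A\subseteq W\setminus Y$, whose $W$-marginal is at most the uniform distribution on windows containing $Y$. Then for every positive integer $k\le\sqrt\lambda/2$,
\[
\E_R\Big(\sum_{W,A}\xi(W,A)\,\rho^{-|A|}\one[A\subseteq R]\Big)^k\le2.
\]
\end{claim}
\begin{proof}
The left side is the sum of $\prod_{l\le k}\xi(W_l,A_l)\rho^{-|A_l\cap B_l|}$ over $k$-tuples of pairs, where $B_l=A_1\cup\dots\cup A_{l-1}$. Let $W$ be a uniform window containing $Y$. If $B$ is disjoint from $Y$ and $|B|\le kU$, then
\[
\E_W\rho^{-|W\cap B|}\le\sum_{B'\subseteq B}\rho^{-|B'|}\Pr(B'\subseteq W)\le\Big(1+\frac U{\rho N}\Big)^{kU}\le e^{k/\lambda}.
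\]
Summing out the pairs from last to first gives the bound $e^{k^2/\lambda}\le2$.
\end{proof}

Given $\omega$, each hub $w$ independently draws a \emph{record}. With the probabilities given by $\pi_w^R$, the record is a tuple and the hub is \emph{active}. With the remaining probability the hub is \emph{passive}, and its record is just a set $S$, drawn in proportion to $(1-g(S))_+\,\mu_N(S)$. Here $\mu_N$ is the law of a $p$-sample of $[N]$, and $g\mu_N$ is the $S$-marginal of $\pi_w^R$. In both cases the record defines a set $S_w$. An active hub is \emph{usable} if $T\cap R=\emptyset$.

\begin{proposition}\label{prop:record}
The following hold for every hub. Statistical distances are conditioned on $\omega$ and then averaged over $\omega$.
\begin{enumerate}[(a)]
\item The law of $S_w$ is within $O(\lambda^{-30})$ of $\mu_N$.
\item In an active record, let $z=(E\cup T)\cap R$. Replacing $z$ by a fresh $p$-sample of $R\setminus\Delta$ changes the $\pi_w^R$-marginal of $(D,D',z)$ by $O(\lambda^{-30})$.
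\item The hub is usable with probability at least $1/5$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\sk_w$, and first consider $\pi_w^R$ before the replacement by zero. By (i), for each $S$ the measure $\pi_w(W,\Delta,S)/\mu_N(S)$ on pairs $(W,\Delta)$ satisfies Claim~\ref{cl:moment} with $Y=\emptyset$. So $\E_Rg(S)^k\le2\cdot4^{-k}$ for $k=\lfloor\sqrt\lambda/2\rfloor$. The mass of $\pi_w^R$ is $\E_{S\sim\mu_N}g(S)$, so by Jensen's inequality the replacement removes expected mass at most $2\cdot4^{-k}$. The law of $S_w$ exceeds $\mu_N$ by at most $(g-1)_+\mu_N\le g^k\mu_N$. This proves (a).

Before the replacement, the joint measure of the tuple and $R$ has a simple description. Take the tuple from $\pi_w/4$, and let $R$ be the union of $\Delta$ with an independent $\rho$-sample of $[N]$. Except on mass $\rho U=\lambda^{-60}$, we then have $R\cap W=\Delta$. In that case the hub is usable, $z=E\cap R$, and $R\setminus\Delta=R\setminus W$. Since $\frac14\cdot\frac9{10}>\frac15$, this proves (c).

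For (b), the replacement can only decrease the distance. Let $y=(W,T,D,D')$ and $u(y)=\binom NU\pi_w(y)$. By (i), the conditional law of $E$ given $y$ has density at most $1/u(y)$ with respect to a $p$-sample of $[N]\setminus W$. So its divergence from a $p$-sample is at most $\log(1/u(y))$. For each $W$ there are at most $4^U$ numbers $u(y)$, and their sum is at most $1$. Hence
\[
\sum_y\pi_w(y)\log(1/u(y))\le2U+1.
\]
By Shearer's inequality, restricting to an independent $\rho$-sample of the coordinates multiplies the divergence from a product measure by at most $\rho$ in expectation. By Pinsker's and Jensen's inequalities, the distance in (b) is $O(\sqrt{\rho U})=O(\lambda^{-30})$.
\end{proof}

\subsection{Analysis}

For a usable hub $i$, let $G_i$ be the graph in which hub $i$ gets the set $T_i\cup D_i$ and every other hub $w$ gets $S_w$. Say that $i$ is \emph{solved} if it is usable and the protocol is correct on $G_i$. Since $m\lambda^{-30}=o(1)$, we may apply Proposition~\ref{prop:record}(a) and (b) to all hubs at once at a cost of $o(1)$.

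\begin{proposition}\label{prop:solved}
Each hub $i$ is usable but not solved with probability $o(1)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:record}(a), we may assume that the sets $S_w$ for $w\ne i$ are $p$-samples independent of everything else. We compare with a reference experiment. Draw these sets, the coins and $\beta_i$ as before. Independently draw a uniform window $W$ and a pair $(T,D)\sim\hat\mu$ inside it, and let $\tau$ be the resulting law of $(T,D)$. Let $R$ be the union of $D$ with a $\rho$-sample of $[N]$. Together, $\beta_i$ and $R$ determine $\gamma$. Give hub $i$ the set $T\cup D$. This graph is independent of the coins, so the protocol fails on it with probability at most $\delta$.

On the event that $i$ is active, the true law of $(\text{coins},\beta_i,R,T,D)$ has density at most
\[
\frac1{4\tau(T,D)}\sum_{W,D'}\pi_i(W,T,D,D')\,\rho^{-|D'|}\one[D'\subseteq R]
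\]
with respect to the reference law. In the reference experiment, given $(T,D)$, the window is uniform among those containing $T\cup D$. So by (ii), the measure $\pi_i(W,T,D,D')/(\Gamma\tau(T,D))$ on pairs $(W,D')$ satisfies Claim~\ref{cl:moment} with $Y=T\cup D$. The density therefore has second moment at most $\Gamma^2$. By the Cauchy--Schwarz inequality, the true failure probability is at most $\Gamma\sqrt\delta\le4r\delta^{1/4}=o(1)$.
\end{proof}

\begin{proposition}\label{prop:half}
$\E(\#\text{solved hubs})\le\frac12\E(\#\text{usable hubs})+m/100+o(m)$.
\end{proposition}

\begin{proof}
We generate all the graphs $G_i$ in a different way, so that they share the messages of their columns.

\paragraph{Hidden bits.} The measure $\pi_w^R$ is symmetric in $D$ and $D'$. So an active record may be drawn by first choosing $W$, $E$, $T$ and an unordered pair $\{D_w^0,D_w^1\}$, and then setting $D=D_w^{b_w}$ for an independent uniform bit $b_w$.

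\paragraph{Two versions of each column.} For each active $w$, draw disjoint sets $z_w^0,z_w^1\subseteq R\setminus\Delta_w$. Each element independently goes into $z_w^0$ with probability $p$, into $z_w^1$ with probability $p$, and otherwise into neither. For $c\in\{0,1\}$, \emph{version $c$} of column $x$ is adjacent to the passive hubs $w$ with $x\in S_w$, and to the active hubs $w$ with $x\in D_w^{b_w}\cup z_w^c$. Let $M^*$ list the messages of both versions of all columns.

By Proposition~\ref{prop:record}(a) and (b), for each $c$ these adjacencies are within $o(1)$ of independent Bernoulli$(p)$ variables that are independent of the coins. For such adjacencies, the columns send at most $2L\rho N=o(\lambda^{28})$ bits in expectation. So with probability $1-o(1)$, both $|R|$ and the total length of $M^*$ are at most $\lambda^{28}$. We then call $M^*$ \emph{short}. For a given $R$ there are $2^{O(\lambda^{28})}$ short lists.

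\paragraph{Assembling $G_i$.} Let $i$ be usable. For each column $x$, let $c(x)$ be the least $c$ with $x\notin z_i^c$. For each active $w\ne i$, put
\[
z_w=\{x\in R:x\in z_w^{c(x)}\}.
\]
Given $\omega$, the records and the choices $c(x)$, these are independent $p$-samples of the sets $R\setminus\Delta_w$. Draw $C_w$ from the law of $E\cup T$ under $\pi_w^R$, conditioned on the pair $\{D_w^0,D_w^1\}$ and on $(E\cup T)\cap R=z_w$. If this conditioning has probability zero, we give up on $i$. Now give hub $i$ the set $T_i\cup D_i^{b_i}$, each other active hub the set $C_w\cup D_w^{b_w}$, and each passive hub its set $S_w$.

By Proposition~\ref{prop:record}(b), this changes the joint law of $\omega$, the record of $i$, and $G_i$ by $o(1)$. So it suffices to bound the number of hubs solved in the assembled graphs.

\paragraph{Decoding the bits.} Fix all randomness except the bits $b_w$. In the assembled $G_i$, column $x$ has exactly the neighborhood of its version $c(x)$, so its message appears in $M^*$. No other message depends on the bits. For the active hubs this holds because, by our choice of colors,
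\[
\sk_w(C_w\cup D_w^0)=\sk_w(C_w\cup D_w^1)\qquad\text{and}\qquad\sk_i(T_i\cup D_i^0)=\sk_i(T_i\cup D_i^1).
\]
The neighborhoods of the remaining vertices do not depend on the bits at all. So the referee's output on $G_i$ is a function of $M^*$.

The vertices $\beta_i(T_i)$ are leaves. A spanning forest of $G_i$ must therefore join $i$ to a column of $D_i^{b_i}$, and it cannot join $i$ to a column of $D_i^{1-b_i}$. Hence $M^*$ determines a guess for the bit of every usable hub, and the guess is right for every solved hub.

By Hoeffding's inequality, a fixed vector of guesses is right for more than $\frac12\#\text{usable}+m/100$ hubs with probability $e^{-\Omega(m)}$. As $m=\lambda^{29}$, a union bound over the short lists completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Propositions~\ref{prop:solved} and~\ref{prop:half} give $\E(\#\text{usable hubs})\le m/50+o(m)$. This contradicts Proposition~\ref{prop:record}(c). Hence $L>(r\log\lambda)/200=\Omega(\log(n/\delta)\log^2 n)$.
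\end{proof}

\appendix

\section*{Appendix}

\section{A connectivity sketch for small failure probability}\label{app:upper}

\begin{theorem}\label{thm:upper}
For every $0<\delta\le1/2$, connectivity can be decided with failure probability $\delta$ from public-coin linear sketches of the neighborhoods, using $O(\log^3 n+\sqrt{\log(1/\delta)}\log n)$ bits per vertex.
\end{theorem}

Since the sketches are linear, they can be maintained under insertions and deletions. This gives a data structure with $O(n\log^3 n+n\sqrt{\log(1/\delta)}\log n)$ bits in the model of Section~\ref{sec:stream}.

Let $n$ be large and put $t=\lceil\log(n/\delta)\rceil$. We may assume $\sqrt t\log n\le n$, since otherwise each vertex can send its whole neighborhood. The AGM sketch will narrow the search for an empty cut to $2^{O(t)}$ candidates, and the following test will check them.

\begin{lemma}\label{lem:test}
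There is a linear sketch with $O(\log^2 n+\sqrt t\log n)$ bits per vertex, and a test based on it, with the following property for every graph and every vertex set $S$. If no edge leaves $S$, the test accepts. Otherwise it accepts with probability at most $2^{-4t}$.
\end{lemma}

\begin{proof}
For symmetric weights $c_{uv}$ and functions $\phi,\psi$ on the vertices,
\begin{equation}\label{eq:cut}
\sum_{u\in S}\sum_{v\in N(u)}c_{uv}\big(\phi(u)\psi(v)-\psi(u)\phi(v)\big)=\sum_{u\in S}\ \sum_{v\in N(u)\setminus S}c_{uv}\big(\phi(u)\psi(v)-\psi(u)\phi(v)\big).
\end{equation}
The referee can evaluate the left side if each $u$ sends $\sum_{v\in N(u)}c_{uv}\phi(v)$ and $\sum_{v\in N(u)}c_{uv}\psi(v)$. (An $\F_2$ form of this identity is used in \cite{CCMW26} to recover small cuts.) The test accepts if \eqref{eq:cut} vanishes for all the choices below. Let $k=\lceil\sqrt t/\log n\rceil$, and suppose that the cut is nonempty.

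\paragraph{Cuts with no matching larger than $k$.} Random sign vectors form neighborly polytopes \cite{MPT07}. Precisely, there are $y_1,\dots,y_n\in\{\pm1\}^d$ with $d=O(k\log n)$ such that, for each set $C$ of at most $2k$ vertices, some affine function $\psi_C$ of $y_v$ is zero for $v\in C$ and positive for $v\notin C$. Each vertex $u$ sends its degree and $\sum_{v\in N(u)}y_v$, using $O(k\log^2 n)$ bits. The test checks \eqref{eq:cut} over the reals, with unit weights, for all affine functions $\phi,\psi$ of $y_v$.

The cut has an inclusion-minimal vertex cover $C$ with $|C|\le2k$. Take $\psi=\psi_C$ and $\phi=\psi_{C\setminus S}-\psi_{C\cap S}$. Then $\phi$ is positive on $C\cap S$ and negative on $C\setminus S$. A cut edge contributes zero to \eqref{eq:cut} if both ends are in $C$, and a positive amount if exactly one is. By minimality there is an edge of the second kind, so the test rejects.

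\paragraph{Cuts with a matching larger than $k$.} Let $\F$ be a prime field with $n^2\le|\F|\le2n^2$. We claim that there are symmetric weights $c_{uv}\in\F\setminus\{0\}$ such that, in every graph, a cut containing a matching of size $x\ge1$ has a weighted biadjacency matrix of rank more than $x/8$. The proof uses the sparse basis method of Golovnev, Regev and Weinstein \cite{GRW18}.

A counterexample contains, after reordering, a square submatrix with nonzero diagonal and rank at most $1/8$ of its size. Take a smallest nonempty principal submatrix with this property. Let it have rank $\varrho$ and $e$ nonzero entries. Sort its rows from sparsest to densest, and choose a row basis greedily. By minimality, for $j\le\varrho$ the first $8j-7$ rows have rank at least $j$. So the $j$-th basis row is no denser than any of the rows $8j-7,\dots,8j$, and the basis has at most $e/8$ nonzero entries. The same argument gives a column basis with at most $e/8$ nonzero entries.

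A matrix is determined by a row basis and a column basis, together with their positions. So there are at most $(n^2|\F|)^{e/4}\le|\F|^{e/2}$ such matrices with rows and columns indexed by vertices. Each agrees with uniformly random nonzero weights with probability $(|\F|-1)^{-e}$. The sum of $|\F|^{e/2}(|\F|-1)^{-e}$ over $e\ge1$ is less than $1$, which proves the claim.

Fix such weights. Let $\Phi,\Psi\in\F^{n\times d'}$ be uniform and independent, where $d'=\lceil C_0\sqrt t\rceil$ for a large constant $C_0$. The test checks \eqref{eq:cut} for every column $\phi$ of $\Phi$ and every column $\psi$ of $\Psi$. This costs $O(d'\log n)$ bits per vertex. The values checked are the entries of $\Phi^\top W\Psi$, where the $S\times([n]\setminus S)$ block of $W$ is the weighted biadjacency matrix of the cut. So $W$ has $x=\lceil k/8\rceil$ linearly independent columns.

The images of these columns under $\Phi^\top$ are independent uniform vectors in $\F^{d'}$. They span fewer than $x/2$ dimensions with probability at most $2^x|\F|^{-(d'-x)x/2}$. If they span at least $x/2$ dimensions, then $\Phi^\top W\Psi=0$ with probability at most $|\F|^{-d'x/2}$. Since $d'\ge2x$ and $d'x\log|\F|\ge C_0t/4$, the total is at most $2^{-4t}$.
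\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We run $\lceil\log_{4/3}n\rceil$ rounds of the AGM algorithm to build a forest $F$, which may contain some pairs that are not edges. Each round uses $60$ independent copies of the following structure. Every pair of vertices gets a uniform checksum of $\lceil11\log n\rceil$ bits. For each $i\le2\log n+2$, the pairs are sampled independently at rate $2^{-i}$, and each vertex sends the XOR of the names and checksums of its sampled edges. In total this is $O(\log^3 n)$ bits per vertex.

In each round, the referee XORs these strings over each current tree of $F$. If one of the results is the name and checksum of a pair leaving the tree, the tree \emph{proposes} the first such pair. The proposals are added to $F$, skipping any that would close a cycle.

In each copy, a nonempty cut has exactly one sampled edge at some rate with probability at least $1/8$. So a tree with an outgoing edge proposes nothing with probability at most $(7/8)^{60}\le2^{-10}$. Any tree proposes a non-edge with probability at most $n^{-10}$. These events depend only on the randomness of the pairs leaving the tree, and each pair leaves at most two trees. So by Finner's inequality \cite{Fin92}, the probability that such events occur at several given trees in one round is at most the product of the square roots of their probabilities. This has two consequences.
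\begin{enumerate}
\item Suppose that the graph is connected and that a round begins with $x>t$ trees. The probability that at least half of them propose nothing is at most $2^x2^{-10x/4}\le2^{-t}$. Otherwise the number of trees drops by at least a quarter. So $F$ ends with at most $t$ trees, except with probability $O(2^{-t}\log n)$.
\item In any graph, there are at most $n^2$ pairs of a round and a tree index, and the rounds use independent randomness. So $x$ false proposals occur with probability at most $n^{2x}n^{-5x}$. Hence $F$ contains at most $t/\log n$ non-edges, except with probability $2^{-t}$.
\end{enumerate}

Call a nonempty proper vertex set a \emph{candidate} if at most $t/\log n$ pairs of $F$ leave it. The referee answers ``connected'' if $F$ has at most $t$ trees and the test of Lemma~\ref{lem:test}, run with independent randomness, rejects every candidate.

If the graph is disconnected, then by the second item each of its components is a candidate, except with probability $2^{-t}$. The test always accepts a component. If the graph is connected, then by the first item $F$ has at most $t$ trees, except with probability $O(2^{-t}\log n)$. There are then at most $2^tn^{t/\log n}=2^{2t}$ candidates, and all are rejected except with probability $2^{-2t}$. The total failure probability is $O(2^{-t}\log n)\le\delta$.
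\end{proof}

\section{Proof of Lemma~\ref{lem:ur}}\label{app:ur}

Give each $x\in[U]$ an independent uniform number $u_x\in[0,1]$, and let $W_j=\{x:u_x\le\theta_j\}$ for all $j\ge0$. Given $S$, run the following process, starting from $B=\emptyset$.
\begin{enumerate}
\item Let $j=|B|$. If $j\ge r$, \emph{finish}.
\item Let $D=(S\cap W_j)\setminus B$. We say that the process \emph{queries} $(j,D)$.
\item If $D$ contains no member of $\cA_j(S\setminus D)$, \emph{abort}. Otherwise add the elements of the first such member to $B$, and return to step 1.
\end{enumerate}

\begin{claim}\label{cl:finish}
For every fixed $u$, the process finishes with probability at most $\lambda^{-r}$ over $S\sim\mu$.
\end{claim}

\begin{claim}\label{cl:query}
For all fixed $S$, $j<r$ and $D$, the probability over $u$ that the process queries $(j,D)$ is at most $e^{2h}$ times the probability that a $\theta_j$-sample of $S$ equals $D$.
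\end{claim}

By Claim~\ref{cl:query}, the process aborts on $S$ with probability at most $e^{2h}\miss(S)$. So it finishes with probability at least $1/2$ whenever $\miss(S)\le e^{-2h}/2$. By Claim~\ref{cl:finish}, such sets have measure at most $2\lambda^{-r}$, as the lemma states. It remains to prove the claims.

\begin{proof}[Proof of Claim~\ref{cl:finish}]
We show the following by downward induction on $j=|B|$. Conditioned on $B\subseteq S$ and on any value of $S\setminus W_j$, the process started from $B$ finishes with probability at most $\lambda^{j-r}$.

This is trivial for $j\ge r$. For $j<r$, the conditioning determines $T=S\setminus D=(S\setminus W_j)\cup B$. To finish, the process must add some $A\in\cA_j(T)$ with $A\subseteq W_j\setminus B$ and $A\subseteq S$, and must then finish from $B\cup A$. The event $A\subseteq S$ has conditional probability $p^{|A|}$. Condition further on this event and on $S\setminus W_{j+|A|}$, which determines $S\setminus W_j$, and apply the induction hypothesis. The total probability is at most
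\[
\sum_{A\in\cA_j(T)}p^{|A|}\lambda^{j+|A|-r}\le\lambda^{j-r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:query}]
For $i\le j$, let $\Phi_i(E)$ be the probability that a $(\theta_j/\theta_i)$-sample of $E$ equals $D$. Let $\Pi_l=\prod_{l'=1}^{l}(1-e^{-l'/h})^{-1}$. We show by downward induction on $i$ that, given any history ending in a query $(i,E)$, the process queries $(j,D)$ with probability at most $\Pi_{j-i}\Phi_i(E)$.

For $i=j$ this is clear. For $i<j$, we may assume that the process adds a set $A\subseteq E$ with $i+|A|\le j$, since otherwise the probability is zero. Given the history, the numbers $u_x$ for $x\in E$ are independent and uniform in $[0,\theta_i]$. So the next query is $(i+|A|,E')$, where $E'$ is an $e^{-|A|/h}$-sample of $E\setminus A$. Hence
\[
\E\Phi_{i+|A|}(E')=\Phi_i(E\setminus A)\le\big(1-e^{-(j-i)/h}\big)^{-|A|}\Phi_i(E)\le\frac{\Pi_{j-i}}{\Pi_{j-i-|A|}}\,\Phi_i(E),
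\]
which completes the induction.

The first query is $(0,E)$ for a $\theta_0$-sample $E$ of $S$, and $\E\Phi_0(E)$ is the probability that a $\theta_j$-sample of $S$ equals $D$. Finally,
\[
\ln\Pi_j\le h\int_0^\infty-\ln(1-e^{-x})\,dx=\frac{\pi^2h}6\le2h.\qedhere
\]
\end{proof}

\end{document}
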